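\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{recollection}[thm]{Recollection}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{warning}[thm]{Warning}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\cl}{\mathrm{cl}}
\newcommand{\Cor}{\mathrm{Cor}}
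\newcommand{\DM}{\mathrm{DM}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\crs}[1]{\lvert #1\rvert}

\title{An integral quantum product on algebraic cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov--Witten invariants have denominators because stable maps have automorphisms. In characteristic zero, we construct a symmetric monoidal functor from a category of derived Deligne--Mumford correspondences to correspondences in integral algebraic cobordism. It gives algebraic cobordism valued Gromov--Witten invariants of every smooth projective variety in every genus, which solves a problem of Abouzaid and Bai. We show that the genus zero invariants satisfy the WDVV equation, i.e., they define an associative quantum product on algebraic cobordism with no prime inverted.
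\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Quillen characterized complex cobordism by its Gysin maps \cite{Qui71}, and Levine and Morel built algebraic cobordism $\Omega_*$ on the same principle \cite{LM07}. In either theory, a smooth compact moduli space has a class which remembers all of its Chern numbers. Kontsevich suggested at the outset that Gromov--Witten invariants should be classes of this kind \cite[\S1.5]{Kon95}. The difficulty is that stable maps form a Deligne--Mumford stack, so the evaluation maps are not representable. The virtual class of \cite{BF97,LT98} can be pushed forward along them only after the orders of the automorphism groups have been inverted.

Abouzaid and Bai recently constructed integral complex cobordism valued invariants of closed symplectic manifolds \cite{AB24}. An essential step of their construction is a general position argument in the smooth category, and they pose it as an open problem to define complex or algebraic cobordism valued Gromov--Witten invariants within algebraic geometry \cite[\S1.5]{AB24}. They also point out that the resolutions of singularities they use are not multiplicative. This matters for the quantum product, whose associativity compares one moduli space with fiber products of others.

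We solve this problem, and we prove associativity. Our formulation in terms of correspondences comes from Blakey and Keenan \cite{BK26}. They organize the Gysin maps of geometric cobordism into a symmetric monoidal category of correspondences in which the objects are smooth and the apexes are derived. They define transfers by means of standard presentations, and they obtain products from the monoidal structure. We work with algebraic correspondences and allow the apex to be a stack.

\subsection{Main results}
Fix an algebraically closed field $k$ of characteristic zero. By a \emph{stack} we mean a quasi-smooth derived Deligne--Mumford stack over $k$ whose classical truncation is separated and of finite type. We write $\crs{\cW}$ for the coarse space of that truncation. We impose a quasi-projectivity condition, called \emph{admissibility} (Definition~\ref{def:adm}), which holds for stacks of stable maps. Consider two symmetric monoidal categories whose objects are the smooth projective varieties.
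\begin{enumerate}
\item In $\Cor^{\DM}$, a morphism from $X$ to $Y$ is a projective stack over $X\times Y$, up to equivalence. Composition is the derived fiber product.
\item In $\Cor_\Omega$, a morphism from $X$ to $Y$ is an element of $\Omega_*(X\times Y)$.
\end{enumerate}

\begin{thm}\label{thm:A}
Every admissible stack $\cW$ of virtual dimension $d$ has a class $[\cW]\in\Omega_d(\crs{\cW})$. It is invariant under equivalences, additive under disjoint union, and has the following properties.
\begin{enumerate}
\item If $\cW$ is smooth, then $[\cW]$ is the class of a resolution of those components of $\crs{\cW}$ over which the generic stabilizer is trivial.
\item If $\cW\to B\xleftarrow{g}B'$ with $B,B'$ smooth quasi-projective varieties, then $[\cW\times_BB']=g^![\cW]$.
\item $[\cW_1\times\cW_2]=[\cW_1]\times[\cW_2]$.
\end{enumerate}
These classes define a symmetric monoidal functor
\begin{equation}
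\Tr:\Cor^{\DM}\to\Cor_\Omega.
\end{equation}
\end{thm}

The classes also satisfy the double point relation, with no hypothesis on the action of the stabilizers on the normal bundles (Theorem~\ref{thm:degen}). Applying Theorem~\ref{thm:A} to stable maps gives the following.

\begin{thm}\label{thm:B}
Let $X$ be a smooth projective variety, $\beta$ a curve class, and $2g-2+n>0$. There is a class
\begin{equation}
\GW_{g,n,\beta}(X)\in\Omega_d(\overline M_{g,n}\times X^n),\qquad d=(1-g)(\dim X-3)+c_1(X)\cdot\beta+n,
\end{equation}
where $\overline M_{g,n}$ is the coarse moduli space. It is invariant under permutations of the markings and under deformations of $X$. If the stable maps in question have no automorphisms, it is the image of the usual virtual class of their moduli scheme.
\end{thm}

Let $\Omega^*(X)[[q]]$ denote the group of formal sums $\sum a_\beta q^\beta$ over effective curve classes. The three-pointed genus zero invariants give a correspondence $A$ from $X\times X$ to $X$. The two-pointed graph spaces give a correspondence $G\equiv\id+O(q)$ from $X$ to $X$; see Construction~\ref{con:AG}.

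\begin{thm}\label{thm:C}
For every smooth projective variety $X$, the correspondence
\begin{equation}
\mu\equiv G^{-1}\circ A
\end{equation}
makes $X$ a commutative, associative and unital algebra in $\Cor_\Omega[[q]]$. Modulo $q$, it is the intersection product. The induced product $\star$ on $\Omega^*(X)[[q]]$ is Frobenius for the symmetric pairing $\langle a,b\rangle\equiv\int_XG(a)\cdot b$. The same holds for the big quantum product, over a divided power algebra.
\end{thm}

Cobordism correspondences act on every oriented cohomology theory, so we obtain the following.

\begin{cor}\label{cor:D}
The groups $\mathrm{CH}^*(X)[[q]]$, $K_0(X)[[q]]$ and, when $k=\mathbb{C}$, $\mathrm{MU}^*(X(\mathbb{C}))[[q]]$ carry quantum products with integer coefficients, compatible with the natural maps from $\Omega^*(X)[[q]]$.
\end{cor}

\subsection{Other flavors of invariants}
For homogeneous $X$, the product on Chow groups is the usual small quantum product (Example~\ref{ex:hom}). In general the invariants are different from the usual ones.

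\begin{warning}
We have $[B\Gamma]=0$ for every non-trivial finite group $\Gamma$. Thus $[\cW]$ is not an integral lift of the Behrend--Fantechi class. As in \cite{AB24}, it counts the part of a generic deformation which has no automorphisms.
\end{warning}

The classes depend on a resolution procedure, which is fixed once and for all in Appendix~\ref{app}. Their definition uses the derived structure and not only its obstruction theory. We do not compare them with the symplectic classes of \cite{AB24}. Our gluing formula is for genus zero, and we prove none in higher genus.

\subsection{Relationship to symplectic Gromov--Witten theory}
The idea of perturbing by equivariant polynomials and keeping the closure of the free locus is due to Fukaya and Ono \cite{FO01}. It was developed by Parker \cite{Par13} and by Bai and Xu \cite{BX22}, who obtained integer valued invariants; see \cite{BX26} for the compatibility of these perturbations with products. Abouzaid and Bai added the idea of applying a functorial resolution to the resulting local models. We use both ideas. In place of a generic smooth perturbation, we resolve the total space of a sufficiently large algebraic family of perturbations and then apply a Gysin map.

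Abouzaid, McLean and Smith construct quantum products in complex $K$-theory and in $K(n)$-local complex oriented theories \cite{AMS23}. Their gluing formula is expressed through the formal group law. That argument is not available here, because $[\cW]$ is only a module over characteristic classes of bundles on the coarse space, and the boundary divisors need not be Cartier there. We replace it with a geometric degeneration formula.

\subsection{Relationship to other work}
Virtual classes in $\Omega_*$ for schemes are due to Lowrey and Sch\"urg \cite{LS16} and to Shen \cite{She16}. Khan \cite{Kha19} constructs motivic virtual classes for derived stacks, using rational or \'etale coefficients for non-representable pushforward. Coates and Givental \cite{CG06} define quantum cobordism with rational coefficients. The correction of the pairing by two-pointed invariants originates in quantum $K$-theory \cite{Giv00,Lee04}. The double point relation is that of Levine and Pandharipande \cite{LP09}, and the chains in our degeneration formula are the local models of Li's expanded degenerations \cite{Li01}.

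\subsection{Outline}
In Section~\ref{sec:stacks}, we recall algebraic cobordism and prove that standard presentations of stacks exist and can be compared. In Section~\ref{sec:rigid}, we define the class of a \emph{rigid} stack by resolving singularities. Section~\ref{sec:transfers} extends the definition to all admissible stacks and constructs $\Tr$. Section~\ref{sec:degen} proves the degeneration formula. In Section~\ref{sec:quantum}, we apply these results to stable maps. Appendix~\ref{app}, which is independent of the rest, constructs a functorial resolution of singularities that commutes with products.

\subsection{Notation and terminology}
\begin{itemize}
\item A variety is a reduced separated $k$-scheme of finite type, possibly reducible. Outside Appendix~\ref{app}, varieties are quasi-projective.
\item Fiber products and zero loci $Z(\sigma)$ of stacks are derived. Those of coarse spaces and of their subschemes are classical.
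\item $\cW_\cl$ is the classical truncation, and $\pi:\cW_\cl\to\crs{\cW}$ is the coarse space map.
\item $\bP(E)$ parametrizes lines in $E$.
\item We often omit pushforward along a projective map when the group containing an equation is specified.
\end{itemize}

\section{Algebraic cobordism and derived stacks}\label{sec:stacks}

\subsection{Algebraic cobordism, after Levine--Morel}

\begin{recollection}\label{rec:omega}
The groups $\Omega_*(T)$ of a quasi-projective scheme $T$ depend only on $T_{\rm red}$. They have projective pushforwards, smooth pullbacks and external products, and a smooth variety $T$ has a fundamental class $[T]$. We use the following results.
\begin{enumerate}
\item For $T'\subset T$ closed, $\Omega_*(T')\to\Omega_*(T)\to\Omega_*(T\setminus T')\to0$ is exact \cite[Theorem 3.2.7]{LM07}.
\item Pullback along a torsor under a vector bundle is an isomorphism \cite[Theorem 3.6.3]{LM07}.
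\item For a morphism $g:B'\to B$ of smooth varieties and a morphism $T\to B$, there is a refined pullback $g^!:\Omega_*(T)\to\Omega_*(T\times_BB')$ \cite[\S6.6]{LM07}. It is functorial in $g$ and unchanged by smooth base change of $g$. It commutes with projective pushforward, smooth pullback, products, and other refined pullbacks. It is the smooth pullback when $g$ is smooth. If $T$ is smooth and transverse to $g$, then $g^![T]=[T\times_BB']$.
\end{enumerate}
Composition in $\Cor_\Omega$ is the external product, followed by refined pullback along the diagonal of the middle variety, followed by pushforward.
\end{recollection}

\subsection{Admissible stacks}
In characteristic zero, $\pi_*$ is exact on quasi-coherent sheaves, and coarse spaces commute with base change and products \cite[\S2.3]{AV02}. Suppose an \'etale morphism of stacks induces isomorphisms on stabilizers along a closed subset. Then it does so on a neighborhood, and there its truncation is the base change of an \'etale morphism of coarse spaces \cite{Ryd13}.

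\begin{defin}\label{def:adm}
A vector bundle is \emph{faithful} if every stabilizer acts faithfully on its fiber. Let $\cW$ be a stack which has a faithful vector bundle.
\begin{itemize}
\item $\cW$ is \emph{coarsely affine} if $\crs{\cW}$ is affine.
\item $\cW$ is \emph{admissible} if there is a morphism $\cW\to S$ to a smooth variety such that $\crs{\cW}\to S$ is affine.
\item $\cW$ is \emph{projective} over a smooth affine variety $B$ if it is proper over $B$ and has a line bundle $L$ such that a power of $L|_{\cW_\cl}$ is pulled back from an ample line bundle on $\crs{\cW}$. When no base is named, $B=\Spec k$.
\end{itemize}
\end{defin}

Admissibility is preserved by products and by passing to quasi-smooth closed substacks. Hence it is preserved by base change along morphisms of smooth varieties. Projectivity is preserved by products, by passing to quasi-smooth closed substacks, and by forming projective bundles; for the last, use $\cO(1)\otimes L^a$ with $a\gg0$.

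\begin{lem}\label{lem:proj}
A stack which is projective over a smooth affine variety $B$ is admissible.
\end{lem}

\begin{proof}
Replace $L$ by a power which descends. The homotopy sheaves of $\cO_\cW$ are coherent, and only finitely many are non-zero because $\cW$ is quasi-smooth. By Serre vanishing on $\crs{\cW}$, their twists by $L^a$ have no higher cohomology for $a\gg0$. So every section of $L^a$ on $\cW_\cl$ lifts to $\cW$. This gives a morphism $\cW\to B\times\bP^N$ which is a closed immersion on coarse spaces.
\end{proof}

If $\cW$ is coarsely affine, the frame bundle of a faithful bundle is affine, so $\cW=[\Spec R/\GL_r]$ for a derived ring $R$. Since $\GL_r$ is linearly reductive, maps out of a vector bundle lift along any map of connective modules which is surjective on $\pi_0$. Moreover, every coherent sheaf is a quotient of a bundle associated to a representation of $\GL_r$. Two disjoint closed subsets of $\cW$ are separated by a function. To \emph{shrink} a coarsely affine stack around a closed substack means to invert a function which is a unit on that substack.

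\subsection{Standard presentations}

\begin{defin}
A \emph{standard presentation} of a coarsely affine stack $\cW$ consists of a smooth coarsely affine stack $\cU$, a vector bundle $E$ on $\cU$, a section $\sigma$, and an equivalence $\cW\simeq Z(\sigma)$.
\end{defin}

The next lemma is a global form of the local structure of quasi-smooth immersions \cite[Proposition 2.3.8]{KR18}.

\begin{lem}\label{lem:exist}
Let $f:\cW\to\cU_0$ be a morphism of coarsely affine stacks, with $\cU_0$ smooth. Then $\cW$ has a standard presentation $(\cU,E,\sigma)$ for which $f$ extends to a smooth morphism $\cU\to\cU_0$.
\end{lem}

\begin{proof}
Write $\cW=[\Spec R/\GL_r]$, and choose an equivariant closed immersion of $\Spec R$ into a representation $V$. All orbits in $\Spec R$ are closed and have finite stabilizers, so they are stable in the sense of geometric invariant theory. Choose an invariant function $h$ on $V$ which is $1$ on these orbits and $0$ off the stable locus. Then $\cU_1\equiv[V_h/\GL_r]$ is smooth and coarsely affine.

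The morphism $\cW\to\cU_0\times\cU_1$ is affine, so it factors through a closed immersion into the total space $\cU_2$ of a vector bundle. The conormal bundle $N_2^\vee$ of this immersion is a summand of $F|_\cW$ for some bundle $F$ on $\cU_2$. Let $\cU\to\cU_2$ be the smooth affine morphism parametrizing direct sum decompositions of $F$. The immersion lifts to $\cU$. Its conormal bundle there is $N_2^\vee\oplus\Omega_{\cU/\cU_2}|_\cW$, which is the restriction of a bundle $E^\vee$ on $\cU$.

Let $\cI$ be the fiber of $\cO_\cU\to\cO_\cW$. The map from $\cI$ to the conormal bundle is surjective on $\pi_0$, so we can lift $E^\vee\to E^\vee|_\cW$ to $\cI$. This gives a section $\sigma$ of $E$ and a closed immersion $\cW\to Z(\sigma)$. The latter is an isomorphism on conormal bundles, hence \'etale. So $\cW$ is open and closed in $Z(\sigma)$, and we shrink $\cU$.
\end{proof}

\begin{lem}\label{lem:compare}
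Let $(\cU,E,\sigma)$ and $(\cU',E',\sigma')$ be standard presentations of $\cW$, and let $r:\cU'\to\cU$ be a smooth morphism under $\cW$. After shrinking $\cU'$, there is a decomposition
\begin{equation}
E'=r^*E\oplus F,\qquad\sigma'=(r^*\sigma,\tau),
\end{equation}
such that $Z(\tau)\to\cU$ is the base change of an \'etale morphism of coarse spaces.
\end{lem}

\begin{proof}
With notation as in the previous proof, $E'^\vee\to\cI'$ is surjective on $\pi_0$. So the composite $r^*E^\vee\to r^*\cI\to\cI'$ lifts to a map $\phi:r^*E^\vee\to E'^\vee$, and $\sigma'\circ\phi=r^*\sigma$. Along $\cW$, the map $\phi$ is the first map in the exact sequence of conormal bundles
\begin{equation}
0\to E^\vee|_\cW\to E'^\vee|_\cW\to\Omega_{\cU'/\cU}|_\cW\to0.
\end{equation}
After shrinking, $\phi$ is therefore the inclusion of a summand. Let $F^\vee$ be a complement and put $\tau\equiv\sigma'|_{F^\vee}$. Then $d\tau:F^\vee\to\Omega_{\cU'/\cU}$ is an isomorphism along $\cW$, so $Z(\tau)\to\cU$ is \'etale along $\cW$. It induces isomorphisms on stabilizers there, because $\cW$ is a closed substack of both. Shrink once more.
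\end{proof}

\section{Rigid stacks and fundamental classes}\label{sec:rigid}

All coarse spaces in this section are quasi-projective. We write $\widetilde Y\to Y$ for the resolution of a variety $Y$ given by Theorem~\ref{thm:res}. It is projective, and it commutes with smooth morphisms and with products.

\subsection{Resolving the main component}

\begin{defin}
The \emph{obstruction sheaf} of $\cZ$ is $\Ob_\cZ\equiv H^1(T_\cZ|_{\cZ_\cl})$, where $T_\cZ$ is the tangent complex. We say $\cZ$ is \emph{rigid} if $\pi_*\Ob_\cZ=0$.
\end{defin}

A derived scheme is rigid exactly when it is smooth. A rigid stack can be singular, because $\Ob_\cZ$ may be non-zero and have no invariants.

\begin{construction}\label{con:rigid}
Let $\cZ$ be rigid of virtual dimension $d$. The open substack of points with trivial stabilizer is a smooth variety of dimension $d$. Its closure in $\crs{\cZ}$ is a variety $Y(\cZ)$, the \emph{main component}. We define
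\begin{equation}
[\cZ]\equiv\big[\widetilde{Y(\cZ)}\to\crs{\cZ}\big]\in\Omega_d(\crs{\cZ}).
\end{equation}
\end{construction}

\begin{lem}\label{lem:easy}
\begin{enumerate}
\item Let $\cZ$ be rigid, and let $\cZ'\to\cZ$ be a smooth morphism whose truncation is the base change of a smooth morphism $e:\crs{\cZ'}\to\crs{\cZ}$. Then $\cZ'$ is rigid and $[\cZ']=e^*[\cZ]$.
\item If $\cZ_1$ and $\cZ_2$ are rigid, so is $\cZ_1\times\cZ_2$, and $[\cZ_1\times\cZ_2]=[\cZ_1]\times[\cZ_2]$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), $\pi_*\Ob$ and the main component both pull back along $e$. In (2), the obstruction sheaf is the sum of the two pullbacks, so its invariants vanish, and the main component is $Y(\cZ_1)\times Y(\cZ_2)$. Now apply Theorem~\ref{thm:res}.
\end{proof}

\subsection{Transversality}
The following result takes the place of general position.

\begin{prop}\label{prop:transverse}
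Let $\cZ\to B\xleftarrow{g}B'$, with $B$ and $B'$ smooth varieties. If $\cZ$ and $\cZ'\equiv\cZ\times_BB'$ are both rigid, then $g^![\cZ]=[\cZ']$.
\end{prop}

\begin{proof}
Factor $g$ as its graph followed by a projection. By Lemma~\ref{lem:easy}(1), we may assume that $g$ is a closed immersion. Put $Y\equiv Y(\cZ)$ and $Y'\equiv Y(\cZ')$. It suffices to show that $\widetilde Y$ is transverse to $B'$, with $\widetilde Y\times_BB'=\widetilde{Y'}$. Isomorphisms between resolutions of $Y'$ are unique, so this can be checked \'etale locally near a closed point $z\in\crs{\cZ'}$. Let $h=(h_1,\dots,h_m)$ be local equations of $B'$ with independent differentials.

We first construct vector fields. The sheaf $\mathcal H\equiv H^1(T_{\cZ/\bA^m}|_{\cZ_\cl})$ is the top cohomology of a perfect complex, so $\mathcal H/h\mathcal H=\Ob_{\cZ'}$. Since $\pi_*$ is exact, $\pi_*\mathcal H/h\,\pi_*\mathcal H=0$. By Nakayama's lemma, $\pi_*\mathcal H$ vanishes near $z$. Applying $\pi_*$ to the exact sequence
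\begin{equation}
\mathrm{Der}(\cO_{\cZ_\cl})\xrightarrow{dh}\cO_{\cZ_\cl}^m\to\mathcal H
\end{equation}
gives derivations $\xi_1,\dots,\xi_m$ near $z$ with $\xi_i(h_j)=\delta_{ij}$.

Let $R$ be the complete local ring of $\cZ_\cl$ at $z$, with its action of the stabilizer $\Gamma$. The $h_i$ and $\xi_i$ are $\Gamma$-invariant. As in Zariski's lemma, the Taylor expansion
\begin{equation}
R\to(R/h_1)[[h_1]],\qquad a\mapsto\sum_{i\geq0}\overline{\xi_1^i(a)}\,\frac{h_1^i}{i!},
\end{equation}
is an equivariant ring isomorphism. Indeed, it sends $h_1$ to $h_1$, it is an isomorphism modulo $h_1$, and $h_1$ is a non-zero-divisor in the target. It also fixes the other $h_j$, and the other $\xi_j$ descend to $R/h_1$. Repeating, we obtain an equivariant isomorphism of $k[[h]]$-algebras
\begin{equation}
R\cong(R/h)[[h]]
\end{equation}
which is the identity modulo $h$.

The free locus in $\Spec R$ is the complement of the fixed loci of the non-trivial elements of $\Gamma$, and scheme-theoretic closure commutes with flat base change. Taking invariants therefore gives $\widehat\cO_{Y,z}\cong\widehat\cO_{Y',z}[[h]]$, where both sides may be zero. In particular, $Y\times_BB'=Y'$ as schemes.

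By Artin approximation \cite[Corollary 2.6]{Art69}, two schemes of finite type over $\bA^m$ whose complete local rings are isomorphic over $\bA^m$ have a common \'etale neighborhood. So there is a variety $N$ with \'etale maps
\begin{equation}
Y\leftarrow N\to Y'\times\bA^m
\end{equation}
over $\bA^m$, the first of which covers $z$. The second map shows that $\widetilde N\to\bA^m$ is smooth and that its fiber over $0$ is the resolution of the fiber $N_0$. The first map identifies $\widetilde N$ with the pullback of $\widetilde Y$, and $\widetilde{N_0}$ with the pullback of $\widetilde{Y'}$. This proves the claim.
\end{proof}

\section{Stacky correspondences and transfers}\label{sec:transfers}

\subsection{The class of a standard presentation}

\begin{construction}\label{con:affine}
Let $(\cU,E,\sigma)$ be a standard presentation of $\cW$. Choose a finite-dimensional vector space $P$ and a linear map $P\to\Gamma(\cU,E)$ whose image generates $\Gamma(\cU,E)$ over $\Gamma(\cU,\cO)$. Regard $P$ as an affine space, and put
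\begin{equation}
\cZ_P\equiv Z(\sigma+p)\subset\cU\times P.
\end{equation}
The derivatives of $\sigma+p$ in the directions of $P$ generate the invariant sections of $E$. Hence $\cZ_P$ is rigid. Its fiber over $0\in P$ is $\cW$, and we define
\begin{equation}
[\cW]\equiv0^![\cZ_P]\in\Omega_*(\crs{\cW}).
\end{equation}
\end{construction}

If $\cW$ is itself rigid, this agrees with Construction~\ref{con:rigid}, by Proposition~\ref{prop:transverse}.

\begin{prop}\label{prop:indep}
The class $[\cW]$ depends only on the coarsely affine stack $\cW$.
\end{prop}

\begin{proof}
If $P\subset P'$, then $\cZ_P=\cZ_{P'}\times_{P'}P$, so the two classes agree by Proposition~\ref{prop:transverse}. Any two choices of $P$ are contained in their direct sum. Thus the class is independent of $P$. Shrinking $\cU$ does not change it, by Lemma~\ref{lem:easy}(1).

Given two presentations, apply Lemma~\ref{lem:exist} to the product of their ambient stacks. We get a third presentation with a smooth morphism to each. So it suffices to compare the two presentations of Lemma~\ref{lem:compare}. Choose $P$ for $\cU$, map it to sections of $r^*E\subset E'$, and enlarge it to a generating space $P'$ for $\cU'$. Then
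\begin{equation}
\cZ'_{P'}\times_{P'}P=Z\big(r^*(\sigma+p),\tau\big)=\cZ_P\times_\cU Z(\tau).
\end{equation}
By Lemma~\ref{lem:easy}(1), this stack is rigid, and its class is the pullback of $[\cZ_P]$ along an \'etale map of coarse spaces. That map is the identity of $\crs{\cW}$ over $0\in P$. By Proposition~\ref{prop:transverse}, its class is also the refined pullback of $[\cZ'_{P'}]$ to $P$. Now apply $0^!$.
\end{proof}

\begin{lem}\label{lem:affbc}
Products of coarsely affine stacks satisfy $[\cW_1\times\cW_2]=[\cW_1]\times[\cW_2]$. If $\cW$ is coarsely affine and $\cW\to B\xleftarrow{g}B'$, with $B,B'$ smooth varieties and $B'$ affine, then $[\cW\times_BB']=g^![\cW]$.
\end{lem}

\begin{proof}
For the first claim, use the product presentation. The space $P_1\oplus P_2$ generates the invariant sections, and its stack is $\cZ_{P_1}\times\cZ_{P_2}$. Apply Lemma~\ref{lem:easy}(2).

For the second claim, choose a \emph{Jouanolou device} $J\to B$, that is, a torsor under a vector bundle with affine total space \cite{Jou73}. Its pullback to $\cW$ has a section, so $\cW\to B$ lifts to $J$. Replacing $g$ by its base change to $J$, we may assume that $B$ is affine. By Lemma~\ref{lem:exist}, there is a presentation with $\cU\to B$ smooth. Its base change to $B'$ is a presentation of $\cW\times_BB'$. A generating space $P$ remains generating, because taking invariants commutes with this base change. Hence $\cZ_P\times_BB'$ is rigid and computes $[\cW\times_BB']$. Proposition~\ref{prop:transverse} gives
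\begin{equation}
[\cW\times_BB']=0^!g^![\cZ_P]=g^!0^![\cZ_P]=g^![\cW].\qedhere
\end{equation}
\end{proof}

\subsection{The transfer functor}

\begin{construction}\label{con:general}
Let $\cW$ be admissible. Choose $\cW\to S$ as in Definition~\ref{def:adm} and a Jouanolou device $J\to S$. Then $\cW_J\equiv\cW\times_SJ$ is coarsely affine. Using Recollection~\ref{rec:omega}(2), we define $[\cW]$ to be the unique class whose pullback is $[\cW_J]$.
\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Consider two choices $J_1\to S_1$ and $J_2\to S_2$. By Lemma~\ref{lem:affbc}, both $[\cW_{J_1}]$ and $[\cW_{J_2}]$ pull back to the class of $\cW\times_{S_1\times S_2}(J_1\times J_2)$. So $[\cW]$ is well defined. Invariance under equivalences and additivity are clear from the construction.

A smooth stack is rigid, so (1) follows from Construction~\ref{con:rigid} and Lemma~\ref{lem:easy}(1). For (3), use the product of two Jouanolou devices and Lemma~\ref{lem:affbc}. For (2), choose Jouanolou devices $J\to S$ and $J'\to B'$. The map $\crs{\cW\times_BB'}\to S\times B'$ is affine, so $[\cW\times_BB']$ pulls back to $[\cW_J\times_BJ']$. By Lemma~\ref{lem:affbc}, the latter is the refined pullback of $[\cW_J]$ along $J'\to B$, which is also the pullback of $g^![\cW]$.

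Finally, let $\Tr$ send a projective stack $\cW\to X\times Y$ to the image of $[\cW]$ in $\Omega_*(X\times Y)$. It preserves identities and symmetries by (1), and tensor products by (3). It preserves composition because (2) and (3) give
\begin{equation}
[\cW\times_Y\cW']=\Delta_Y^!\big([\cW]\times[\cW']\big).\qedhere
\end{equation}
\end{proof}

\begin{rem}\label{rem:schemes}
If $\cW$ is a derived scheme, then $\cU$ can be taken to be a scheme and $\cZ_P$ is smooth. So on derived schemes, $[\cW]$ is determined by its values on smooth varieties and by property (2). It is therefore the usual virtual class \cite{LS16}.
\end{rem}

\begin{cor}[Homotopy invariance]\label{cor:htpy}
Let $B$ be a product of affine and projective lines, and let $\cW\to B$ be a morphism from an admissible stack. Suppose $\crs{\cW}_{\rm red}\to T\times B$ is a projective morphism over $B$. Then the image of the class of the fiber $\cW_b$ in $\Omega_*(T)$ is independent of $b\in B(k)$.
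\end{cor}

\begin{proof}
Any two points of $B$ are joined by a chain of affine lines, so we may assume $B=\bA^1$. The image of $[\cW]$ in $\Omega_*(T\times\bA^1)$ is pulled back from $T$. Apply Theorem~\ref{thm:A}(2).
\end{proof}

\section{Degenerations}\label{sec:degen}

The classes $[\cW]$ do not obey the usual calculus of first Chern classes for line bundles on which the stabilizers act non-trivially. We show that a vanishing statement about supports survives, and that it is enough to compute a normal crossings degeneration.

\subsection{Cutting and pasting}

\begin{lem}\label{lem:cut}
Let $\cP$ be an admissible stack with an open cover $O_0,\dots,O_n$. For each $j$, let $(N_j^0,s_j^0)$ and $(N_j^1,s_j^1)$ be line bundles with sections which are equivalent over $O_j$. For $\epsilon\in\{0,1\}^{n+1}$, put $\cW_\epsilon\equiv Z(s_0^{\epsilon_0},\dots,s_n^{\epsilon_n})$. If $T\subset\crs{\cP}$ is a closed subset containing every $\crs{\cW_\epsilon}$, then
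\begin{equation}
\sum_\epsilon(-1)^{\epsilon_0+\dots+\epsilon_n}[\cW_\epsilon]=0\quad\text{in }\Omega_*(T).
\end{equation}
\end{lem}

\begin{proof}
After pulling back to a Jouanolou device, $\cP$ is coarsely affine. Choose functions $f_j$ on $\cP$, with no common zero, such that $f_j$ vanishes off $O_j$. They define a map $f:\cP\to\bA^{n+1}$ which misses the origin.

Consider the quadric $Q\equiv\{xy=z(1-z)\}$ and the smooth morphism $x:Q\to\bA^1$. This is the standard affine model of the line with a doubled origin \cite{ADF17}. It is covered by
\begin{equation}
Q^0\equiv Q\setminus\{x=0,\ z=1\}\quad\text{and}\quad Q^1\equiv Q\setminus\{x=0,\ z=0\},
\end{equation}
which meet in $\{x\neq0\}$. The map $Q^0\to\bA^1$ is a trivial $\bA^1$-bundle, with fiber coordinate $z/x=y/(1-z)$. For $i=0,1$, the section $x\mapsto(x,0,i)$ lands in $Q^i$. Products of these give sections $\iota_\epsilon:\bA^{n+1}\to Q^{n+1}$.

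Let $\cP'$ and $T'$ be the base changes of $\cP$ and $T$ along $Q^{n+1}\to\bA^{n+1}$. On $\cP'$, glue the pullback of $(N_j^0,s_j^0)$, over the locus where the $j$th coordinate lies in $Q^0$, to the pullback of $(N_j^1,s_j^1)$, over the locus where it lies in $Q^1$. This is possible because the overlap lies over $O_j$. Let $\cW'$ be the common zero locus of the glued sections. It is admissible, its coarse space is supported in $T'$, and its base change along $\iota_\epsilon$ is $\cW_\epsilon$. By Theorem~\ref{thm:A}(2), it suffices to prove that
\begin{equation}
\delta\equiv\sum_\epsilon(-1)^{\epsilon_0+\dots+\epsilon_n}\iota_\epsilon^!:\Omega_*(T')\to\Omega_*(T)
\end{equation}
is zero.

Let $\rho_j$ be the smooth projection from $T'$ which forgets the $j$th copy of $Q$. Then $\iota_\epsilon^!\rho_j^*$ does not depend on $\epsilon_j$, so $\delta\rho_j^*=0$. By Recollection~\ref{rec:omega}(1) and (2), applied to $Q^0$, every class on $T'$ is the sum of a class in the image of $\rho_0^*$ and a class supported over $T\cap\{f_0=0\}$. Repeat this with the second summand and the indices $1,\dots,n$. The last remainder is supported over $f^{-1}(0)=\varnothing$. So the images of the $\rho_j^*$ span $\Omega_*(T')$, and $\delta=0$.
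\end{proof}

\subsection{Chains and the degeneration formula}

\begin{construction}\label{con:chain}
Let $L_a\xrightarrow{t_a}L_{a+1}\to\cdots\to L_b$ be a sequence of line bundles on a stack. Let $[u_v:w_v]$ be the homogeneous coordinates on $\bP_v\equiv\bP(L_v\oplus\cO)$, and write $z_v\equiv u_v/w_v$. On the fiber product of the $\bP_v$, consider the sections
\begin{equation}\label{eq:e}
e_j\equiv t_ju_jw_{j+1}-u_{j+1}w_j,\qquad a\leq j<b.
\end{equation}
These homogenize the equations $z_{j+1}=t_jz_j$. Their common zero locus is the \emph{chain} $\Ch(L_a\to\cdots\to L_b)$. Its fibers are chains of rational curves, with one node for each $t_j$ that vanishes.
\end{construction}

Let $\cW$ be projective over a smooth affine variety, and let
\begin{equation}
\cO=L_0\xrightarrow{t_0}L_1\to\cdots\to L_n\xrightarrow{t_n}L_{n+1}=\cO
\end{equation}
be a sequence of line bundles with composite $t$. Put $\cD\equiv Z(t)$. For a non-empty subset $I=\{i_0<\dots<i_r\}$ of $\{0,\dots,n\}$, put $\cD_I\equiv Z(t_{i_0},\dots,t_{i_r})$. Let $\cP_I$ be the fiber product over $\cD_I$ of the $r$ chains
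\begin{equation}
\Ch(L_{i_{l-1}+1}\to\cdots\to L_{i_l})|_{\cD_I},\qquad1\leq l\leq r.
\end{equation}

\begin{thm}\label{thm:degen}
In $\Omega_*(\crs{\cD})$, we have
\begin{equation}
[\cD]=\sum_{I\neq\varnothing}(-1)^{\#I-1}[\cP_I].
\end{equation}
\end{thm}

\begin{proof}
Let $\cP$ be the fiber product of $\bP_1,\dots,\bP_n$ over $\cW$. It is admissible by Lemma~\ref{lem:proj}. Since $L_0$ and $L_{n+1}$ are trivial, we may assign constant values $z_0=a$ and $z_{n+1}=b$ in $\bP^1$. Then \eqref{eq:e} defines $e_0,\dots,e_n$ on $\cP$. For every subset $I$, including the empty one, put
\begin{equation}
\cP_I(a,b)\equiv Z\big((t_j)_{j\in I},(e_j)_{j\notin I}\big)\subset\cP.
\end{equation}

\emph{Step 1: if $I\neq\varnothing$, then $[\cP_I]=[\cP_I(\infty,0)]$.} The family $\cP_I(a,b)$ lies over $\crs{\cD}$, so its class is independent of $(a,b)$ by Corollary~\ref{cor:htpy}. Take $(a,b)=(0,\infty)$. The equations $e_0,\dots,e_{i_0-1}$ successively cut out the sections $z_1=0,\dots,z_{i_0}=0$. The equations $e_n,\dots,e_{i_r+1}$ successively cut out the sections $z_n=\infty,\dots,z_{i_r+1}=\infty$. The remaining variables and equations define $\cP_I$. Hence $\cP_I(0,\infty)\simeq\cP_I$.

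\emph{Step 2: $[\cD]=[\cP_\varnothing(\infty,0)]$.} Where $t$ is invertible, the equations $e_j$ force $b=ta$. So the family $\cP_\varnothing(a,0)$, for $a\in\bP^1\setminus\{0\}$, lies over $\crs{\cD}$, and its class is constant. At $a=1$, the equations $e_0,\dots,e_{n-1}$ successively cut out the sections $z_v=t_{v-1}\cdots t_0$. The last equation then becomes $t=0$. Hence $\cP_\varnothing(1,0)\simeq\cD$.

\emph{Step 3: $\sum_I(-1)^{\#I}[\cP_I(\infty,0)]=0$.} We now have $[u_0:w_0]=[1:0]$ and $[u_{n+1}:w_{n+1}]=[0:1]$. Deform the equations to
\begin{equation}
e_j^s\equiv t_ju_jw_{j+1}-s\,u_{j+1}w_j,\qquad s\in\bA^1.
\end{equation}
All the resulting families lie over $\crs{\cD}$. This is clear for $I\neq\varnothing$. For $I=\varnothing$, suppose every $t_j$ is invertible at a solution. Then $w_j=0$ implies $w_{j+1}=0$, which contradicts $w_0=0$ and $w_{n+1}=1$. By Corollary~\ref{cor:htpy}, we may therefore set $s=0$.

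The section $e_j^0=t_ju_jw_{j+1}$ is equivalent to $t_j$ over $O_j\equiv\{u_jw_{j+1}\neq0\}$. These opens cover $\cP$. Indeed, at any point, let $j\leq n$ be the largest index with $u_j\neq0$. Then $u_{j+1}=0$, so $w_{j+1}\neq0$. Apply Lemma~\ref{lem:cut}, with $T$ the preimage of $\crs{\cD}$, and push forward to $\crs{\cD}$.

The three steps together give the formula.
\end{proof}

For $n=1$, this is the double point relation
\begin{equation}
[Z(t_0t_1)]=[Z(t_0)]+[Z(t_1)]-\big[\bP(L_1\oplus\cO)|_{Z(t_0,t_1)}\big].
\end{equation}

\begin{example}
Let $\cW=[\bA^1/\mu_2]$ with coordinate $x$, let $L_1$ be the sign character, and let $t_0=t_1=x$. The left side is $1$, since $x^2$ is a coordinate on the coarse space. The first two terms on the right are $[B\mu_2]=0$. So $[\bP^1/\mu_2]$, with the sign character as obstruction bundle, has class $-1$. This agrees with a direct count. An odd rational function on $\bP^1$ with simple zeros at $0$ and $\infty$ has total order $-2$ at the free points, which is $-1$ on the quotient.
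\end{example}

\section{Quantum cobordism}\label{sec:quantum}

\subsection{Gromov--Witten classes}
Fix an embedding $X\subset\bP^N$. Curve classes are taken modulo numerical equivalence, so there are finitely many effective classes of each degree. Let $\cM_{g,n}(X,\beta)$ be the derived stack of stable maps \cite{STV15}. It is an open substack of the derived stack of maps from the universal prestable curve to $X$, and it is proper and quasi-smooth. The same construction applies to a smooth projective family $X_B\to B$, and it commutes with base change in $B$.

\begin{lem}\label{lem:gwproj}
The stack $\cM_{g,n}(X,\beta)$ is projective. For a smooth projective family over a smooth affine variety $B$, the relative stack of stable maps of a given degree is projective over $B$.
\end{lem}

\begin{proof}
These stacks are closed in the stack of stable maps to $\bP^N$, or in its product with $B$. So we may assume $X=\bP^N$. On the universal curve, the line bundle $H\equiv\omega(\sum p_i)\otimes f^*\cO(3)$ is relatively ample. The direct image of a high power of $H$ is a vector bundle. It is faithful because that power is very ample on each fiber. The ample line bundle on the coarse space constructed in \cite[\S4.3]{FP97} comes from determinants of direct images of such tautological bundles on the curve and on its markings. These are all defined on the derived stack.
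\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Define $\GW_{g,n,\beta}(X)$ to be the image of $[\cM_{g,n}(X,\beta)]$ under stabilization and evaluation. Permutations of the markings act by equivalences of stacks, which gives the first invariance. For a family over $B$, every open and closed substack of finite type in the relative moduli stack has a class in $\Omega_*(\overline M_{g,n}\times X_B\times_B\dots\times_BX_B)$. By Theorem~\ref{thm:A}(2), its refined pullback to any $b\in B(k)$ is the class of the corresponding stack of stable maps to $X_b$. This is deformation invariance. The last assertion is Remark~\ref{rem:schemes}.
\end{proof}

\subsection{The splitting formula}
From now on the genus is zero. To include the big quantum product, we allow a finite set $S$ of extra markings. Write $\gamma=(\beta,S)$, and define its \emph{weight} to be $\deg\beta+\#S$. A decomposition $\gamma=\gamma_0+\dots+\gamma_{r+1}$ consists of a decomposition of $\beta$ into effective classes and an ordered partition of $S$. Let $\cM_n(\gamma)$ be the stack of stable maps of class $\beta$ with markings $\{1,\dots,n\}\sqcup S$.

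Let $\fM_n$ be the stack of prestable curves with these markings and with a degree attached to each component, such that components of degree zero have at least three special points \cite{Cos06}. It is \'etale over the stack of prestable curves, hence smooth. The stack $\cM_n(\gamma)$ is open in the derived mapping stack over $\fM_n$. The weight of a subcurve is its degree plus the number of extra markings on it.

\begin{construction}
Let $\gamma$ have weight $m\geq1$. For $0<v<m$, let $D_v\subset\fM_2$ be the divisor of curves with a node which separates $1$ from $2$ and has weight $v$ on the side of $1$. Let $L_1$ be the tangent line at the marking $1$, and put $L_{v+1}\equiv L_v(D_v)$. Pull these back to $\cM_2(\gamma)$, and define the \emph{graph space}
\begin{equation}
\cG(\gamma)\equiv\Ch(L_1\to\cdots\to L_m).
\end{equation}
\end{construction}

Informally, a point of $\cG(\gamma)$ is a map from a curve with one parametrized component on the path from $1$ to $2$. We will use only the definition.

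Let $\cM_4(\gamma)_0$ be the fiber of $\cM_4(\gamma)\to\overline M_{0,4}=\bP^1$ over the boundary point $(12|34)$.

\begin{prop}\label{prop:split}
In $\Omega_*(X^4\times X^S)$, the class $[\cM_4(\gamma)_0]$ is equal to
\begin{equation}
\sum(-1)^r\big[\cM_3(\gamma_0)\times_X\cG(\gamma_1)\times_X\dots\times_X\cG(\gamma_r)\times_X\cM_3(\gamma_{r+1})\big].
\end{equation}
The sum runs over $r\geq0$ and over all decompositions of $\gamma$ in which $\gamma_1,\dots,\gamma_r$ have positive weight.
\end{prop}

\begin{proof}
Let $m$ be the weight of $\gamma$. For $0\leq j\leq m$, let $D_j\subset\fM_4$ be the locus of curves with a node which separates $\{1,2\}$ from $\{3,4\}$ and has weight $j$ on the side of $\{1,2\}$. By stability, the part of a curve between two separating nodes has positive weight. So for each $j$ there is at most one such node. It follows that the $D_j$ are smooth divisors with normal crossings, each defined by the smoothing parameter of its node.

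Choose an affine line in $\overline M_{0,4}$ with a coordinate $t$ vanishing at $(12|34)$, and restrict to its preimage. Up to a unit, $t$ is the product of the smoothing parameters of the separating nodes, so its divisor is $\sum_jD_j$. Put
\begin{equation}
L_v\equiv\cO(D_0+\dots+D_{v-1}),\qquad0\leq v\leq m+1,
\end{equation}
with the natural maps $t_j$, and trivialize $L_{m+1}$ so that their composite is $t$. Pull this sequence back to $\cM_4(\gamma)|_{\bA^1}$, which is projective over $\bA^1$. Theorem~\ref{thm:degen} applies, with $\cD=\cM_4(\gamma)_0$. It remains to identify $\cP_I$ for $I=\{i_0<\dots<i_r\}$.

Cutting at the nodes identifies $\bigcap_{i\in I}D_i$ with a disjoint union of components of $\fM_3\times\fM_2^r\times\fM_3$. The universal curve there is obtained by gluing, and derived mapping stacks turn this pushout into a fiber product; cf.\ \cite{MR18}. Hence
\begin{equation}
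\cD_I\simeq\coprod\cM_3(\gamma_0)\times_X\cM_2(\gamma_1)\times_X\dots\times_X\cM_2(\gamma_r)\times_X\cM_3(\gamma_{r+1}),
\end{equation}
where $\gamma_0$ has weight $i_0$ and $\gamma_l$ has weight $i_l-i_{l-1}$ for $1\leq l\leq r$. For $i_{l-1}<j<i_l$, the divisor $D_j$ restricts to the divisor $D_{j-i_{l-1}}$ of the $l$th copy of $\fM_2$.

On $D_i$, let $T^-$ and $T^+$ be the tangent lines of the two branches at the node, with $T^-$ on the side of $\{1,2\}$. Then $\cO(D_i)|_{D_i}\cong T^-\otimes T^+$. The topological recursion relation gives
\begin{equation}
(T^-)^\vee\cong\cO(D_0+\dots+D_{i-1})|_{D_i}.
\end{equation}
Indeed, contract the first side onto $\bP^1$ using its three distinguished points. The derivative of this contraction at the node is, up to a unit, the product of the smoothing parameters of the nodes separating it from $\{1,2\}$. Therefore $L_{i+1}|_{D_i}\cong T^+$.

Taking $i=i_{l-1}$, we find that the sequence $L_{i_{l-1}+1}\to\cdots\to L_{i_l}$ on $\cD_I$ is pulled back from the sequence on $\cM_2(\gamma_l)$ which defines $\cG(\gamma_l)$. So $\cP_I$ is obtained from $\cD_I$ by replacing each $\cM_2(\gamma_l)$ with $\cG(\gamma_l)$.
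\end{proof}

\subsection{The quantum product}

\begin{construction}\label{con:AG}
Fix $\theta\in\Omega^*(X)$ and a divided power variable $\eta$, so that $\eta^{[a]}\eta^{[b]}=\binom{a+b}{a}\eta^{[a+b]}$. For a correspondence $\cW$ with extra markings $S$, let $\Tr_\theta(\cW)$ be obtained from $\Tr(\cW)$ by inserting $\theta$ at every extra marking. Regard the last distinguished marking as the output and the others as inputs. Summing over $\gamma=(\beta,\{1,\dots,s\})$, define
\begin{align}
A&\equiv\sum_\gamma q^\beta\eta^{[s]}\,\Tr_\theta\big(\cM_3(\gamma)\big)&&:X^2\to X,\\
G&\equiv\id+\sum_{\gamma\neq(0,\varnothing)}q^\beta\eta^{[s]}\,\Tr_\theta\big(\cG(\gamma)\big)&&:X\to X,\\
M&\equiv\sum_\gamma q^\beta\eta^{[s]}\,\Tr_\theta\big(\cM_4(\gamma)_0\big)&&:X^3\to X.
\end{align}
The series $G$ is invertible. The \emph{big quantum product} at $\theta$ is $\mu\equiv G^{-1}\circ A$. The \emph{small quantum product} is the case $\theta=0$.
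\end{construction}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Apply the symmetric monoidal functor $\Tr$ to the terms of Proposition~\ref{prop:split}. The multiplication of divided powers accounts for the partitions of $S$. Since $G^{-1}=\sum_r(-1)^r(G-\id)^r$, we obtain
\begin{equation}\label{eq:wdvv}
M=A\circ\big((G^{-1}\circ A)\times\id\big)=G\circ\mu\circ(\mu\times\id).
\end{equation}
By Corollary~\ref{cor:htpy}, the fiber over any point of $\overline M_{0,4}$ gives the same series $M$. Permuting the four markings permutes these fibers, so $M$ is symmetric. This is the WDVV equation.

The series $A$ is symmetric in its three markings, so $\mu$ is commutative. By \eqref{eq:wdvv}, $\mu\circ(\mu\times\id)$ is symmetric in its three inputs. Together with commutativity, this gives associativity. The constant term of $\mu$ is the class of the small diagonal $\cM_3(0,\varnothing)=X$, which is the intersection product.

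To find the unit, let $\phi:X\to X$ be quantum multiplication by the class $1\in\Omega^0(X)$. Its constant term is the identity, so it is invertible. Put $\mathbf 1\equiv\phi^{-1}(1)$. Associativity gives the equality of correspondences
\begin{equation}
\phi\circ\mu(\mathbf 1,-)=\mu\big(\phi(\mathbf 1),-\big)=\phi.
\end{equation}
Hence $\mu(\mathbf 1,-)=\id$.

Finally, $\langle a\star b,c\rangle=\int_XA(a,b)\cdot c$ is symmetric in $a$, $b$ and $c$. Taking $b=\mathbf 1$ shows that the pairing is symmetric, and then $\langle a\star b,c\rangle=\langle a,b\star c\rangle$. The pairing exhibits $X$ as its own dual in the category of correspondences, since $G$ is invertible.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
Algebraic cobordism maps to each of these theories compatibly with pullbacks, pushforwards and products \cite{LM07}. The images of $\mu$ and $\mathbf 1$ therefore satisfy the same identities of correspondences.
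\end{proof}

\begin{example}\label{ex:hom}
Let $X$ be a projective homogeneous space of a linear algebraic group, and take $\theta=0$. Then $\cM_2(\beta)$ and $\cM_3(\beta)$ are smooth, and maps with irreducible domain are dense in them \cite{FP97}. Such a map with three markings has no automorphisms. By Theorem~\ref{thm:A}(1), the image of $[\cM_3(\beta)]$ in the Chow group is the fundamental class. The image of $[\cG(\beta)]$ in $\mathrm{CH}_*(\crs{\cM_2(\beta)})$ vanishes for dimension reasons. So $G$ acts as the identity on Chow groups, and $(\Omega^*(X)[[q]],\star)$ lifts the usual small quantum Chow ring.
\end{example}

\appendix
\section{Resolutions, compatibly with products}\label{app}

By a \emph{resolution} of a variety $Y$, we mean a projective morphism from a smooth variety which is an isomorphism over the smooth locus, and for which the preimage of that locus is dense. There is at most one isomorphism between two resolutions.

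\begin{thm}\label{thm:res}
One can assign a resolution $\widetilde Y\to Y$ to every variety so that:
\begin{enumerate}
\item $\widetilde{Y'}\cong Y'\times_Y\widetilde Y$ for every smooth morphism $Y'\to Y$;
\item $\widetilde{Y_1\times Y_2}\cong\widetilde{Y_1}\times\widetilde{Y_2}$.
\end{enumerate}
\end{thm}

We start from the following form of Hironaka's theorem, which gives (1) alone.

\begin{recollection}[Theorem 1.2.1 in \cite{Tem12}]\label{rec:hironaka}
Every variety has a canonical finite sequence of blow-ups, with centers lying over the singular locus, which ends in a smooth variety. Its pullback along a smooth morphism becomes the canonical sequence of the source once the blow-ups with empty center are deleted.
\end{recollection}

Normalization is finite and commutes with smooth morphisms and products. So we assume from now on that all varieties to be resolved are normal.

\begin{defin}
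A \emph{polarized resolution} is a resolution together with an effective $\mathbb Q$-divisor $D$, supported over the singular locus, such that $-D$ is relatively ample.
\end{defin}

Let $U\subset Y$ be an open subset containing the smooth locus, with a polarized resolution $(\widetilde U,D)$. For $a\geq1$, let $\cI_a\subset\cO_Y$ be the coherent ideal of functions whose pullback to $\widetilde U$ has divisor at least $aD$. Let $Y_a$ be its blow-up, with exceptional divisor $E_0$. These constructions commute with smooth base change. For sufficiently divisible $a$, normality and relative ampleness give
\begin{equation}\label{eq:blowup}
(Y_a,E_0/a)|_U=(\widetilde U,D).
\end{equation}

\begin{lem}\label{lem:extend}
There is a rule, commuting with smooth morphisms, which extends every such $(\widetilde U,D)$ to a polarized resolution of $Y$.
\end{lem}

\begin{proof}
Fix positive integers $a$ and $l$. Call an open subset $N\subset Y$ \emph{good} if the following hold.
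\begin{enumerate}
\item[(i)] Equation \eqref{eq:blowup} holds over $N\cap U$.
\item[(ii)] Each center in the canonical sequence of $Y_a|_N$ maps onto $N\setminus U$.
\item[(iii)] If $E_1,\dots,E_r$ are the total transforms of the exceptional divisors of this sequence, then the negative of
\begin{equation}
D'\equiv\frac1a\Big(E_0+\sum_{i=1}^rl^{-i}E_i\Big)
\end{equation}
is ample over $N$.
\end{enumerate}
By (ii), pulling back along a smooth morphism deletes either all of the blow-ups or none of them. So the preimage of a good open is good, and $D'$ pulls back. Conversely, the image of a good open under a smooth morphism is good, because the three conditions descend along smooth surjections. The polarized resolutions over the good opens thus agree with each other and with $(\widetilde U,D)$. They glue to an extension over a possibly larger open set. Call this the \emph{$(a,l)$-step}. It commutes with smooth morphisms.

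If $U\neq Y$, some step enlarges $U$. Indeed, choose $a$ satisfying \eqref{eq:blowup}. The centers then lie over $Y\setminus U$ and have closed images. So (ii) holds in a neighborhood $N$ of a generic point of $Y\setminus U$. Choose $c$ such that $H_0\equiv-E_0$ and $H_i\equiv cH_{i-1}-E_i$ are relatively ample on the successive blow-ups. For $l>c$, we have
\begin{equation}
-aD'=l^{-r}H_r+\sum_{i<r}(l-c)\,l^{-i-1}H_i,
\end{equation}
which is relatively ample. This gives (iii).

Now fix a sequence of pairs $(a,l)$ in which every pair occurs infinitely often, and perform the corresponding steps in order. The open sets increase, so they are eventually constant. By the previous paragraph, their final value is $Y$.
\end{proof}

\begin{defin}
An extension of $(\widetilde U,D)|_{N\cap U}$ to a polarized resolution of an open set $N$ is \emph{small} if the preimage of $N\setminus U$ has codimension at least two.
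\end{defin}

The uniqueness in the next lemma is the argument of Matsusaka and Mumford \cite{MM64}.

\begin{lem}\label{lem:small}
Small extensions are unique. There is a largest open set $U^+\supset U$ over which one exists, and both $U^+$ and the extension commute with smooth morphisms.
\end{lem}

\begin{proof}
Let $(p:\widetilde N\to N,D)$ be a small extension. An inequality of divisors can be checked away from codimension two, so $\cI_a|_N=p_*\cO(-aD)$ whenever $aD$ is integral. Hence the extension is $(Y_a,E_0/a)|_N$ for sufficiently divisible $a$. This proves uniqueness, so small extensions glue. For fixed $a$, the condition that $(Y_a,E_0/a)$ be a small extension is local in the smooth topology, which proves the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:res}]
For a closed point $y$ of a normal variety, let
\begin{equation}
c(y)\equiv\dim T_yY-\dim_yY.
\end{equation}
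This function is upper semicontinuous, invariant under smooth morphisms, and additive on products. It vanishes exactly on the smooth locus. Let $Y^{\leq m}$ be the open set where $c\leq m$.

Give $Y^{\leq0}$ the identity resolution with $D=0$. Given the polarized resolution of $U=Y^{\leq m-1}$, first extend it to $U^+\subset Y^{\leq m}$ by Lemma~\ref{lem:small}. Then extend it to $Y^{\leq m}$ by Lemma~\ref{lem:extend}. After finitely many rounds, we have a polarized resolution of $Y$. It satisfies (1), including the polarization.

We prove by induction on $m$ that the polarized resolution of $Y_1\times Y_2$ agrees over $(Y_1\times Y_2)^{\leq m}$ with
\begin{equation}\label{eq:product}
\big(\widetilde{Y_1}\times\widetilde{Y_2},\ D_1\times\widetilde{Y_2}+\widetilde{Y_1}\times D_2\big).
\end{equation}
The claim is local. Consider a point $(y_1,y_2)$ with $c(y_i)=m_i$ and $m_1+m_2=m$, and replace $Y_i$ by $Y_i^{\leq m_i}$. If some $m_i$ is zero, the projection to the other factor is smooth, and the claim follows from (1).

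Otherwise, the complement of $(Y_1\times Y_2)^{\leq m-1}$ is $C_1\times C_2$, where $C_i\equiv\{c=m_i\}$ lies in the singular locus of $Y_i$. The preimage of $C_i$ in $\widetilde{Y_i}$ is nowhere dense. So the preimage of $C_1\times C_2$ in \eqref{eq:product} has codimension at least two. By the inductive hypothesis, \eqref{eq:product} is a small extension. By Lemma~\ref{lem:small}, it is the extension chosen in the construction.
\end{proof}

\end{document}
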